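# The critical regularity for invariant circles of twist maps is 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_0(x,y)=(x+y,y)$ on the cylinder. For $s>5/2$, we prove that every exact area-preserving map sufficiently $C^s$-close to $f_0$ has invariant circles, for most rotation numbers. For $s<5/2$, we construct smooth exact area-preserving maps arbitrarily $C^s$-close to $f_0$ with no invariant circle. This closes the gap between the exponents 2 and 3 left by Herman's theorems.

## 1. Introduction

An *invariant circle* of a map of $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/\mathbb Z$, is an invariant, homotopically nontrivial simple closed curve. We identify maps with their lifts, and $C^s$ denotes the Hölder norm on $\mathbb R^2$. For which $s$ must an exact area-preserving map that is $C^s$-close to $f_0$ have an invariant circle?

**Previous results.**

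- *Existence.* Moser's twist theorem [Mo] holds for $s>3$ (Rüssmann [R2], Herman [H1]) and then gives a positive-measure set of circles (see [KO]). Herman [H2] reached $s=3$ for rotation numbers of constant type. Recent refinements of finitely differentiable KAM theory [Pö, Pa] do not lower the classical Hölder exponents.
- *Destruction of one circle.* The circle with a prescribed rotation number can be destroyed for every $s<3$ [H1], and for every $s$ if that number is Liouville (Mather [Ma]). Mramor and Rink [MR] extended Mather's theorem to monotone recurrence relations.
- *Destruction of all circles.* Takens [T] achieved this for $s=1$, and Herman [H1] for every $s<2$.

Sorrentino and Wang [SW, §1] record the gap between 2 and 3 as open. We improve both bounds until they meet.

**Theorem A.** *Let $s>5/2$ and $\kappa>0$. There is $\varepsilon>0$ with the following property. For every exact area-preserving diffeomorphism $f$ with $\|f-f_0\|_{C^s}\le\varepsilon$, there is a set $\Omega\subset[0,1]$ of measure at least $1-\kappa$ such that, for each $\omega\in\Omega$, $f$ has an invariant $C^1$ graph on which it is $C^1$-conjugate to the rotation by $\omega$.*

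**Theorem B.** *Let $s<5/2$. There are $C^\infty$ exact area-preserving twist maps, arbitrarily $C^s$-close to $f_0$, that have no invariant circle.*

For $s<3$ the set $\Omega$ necessarily depends on $f$. We do not decide the endpoint $s=5/2$.

Chirikov's overlap heuristic [C], which is not used in the proofs, explains the three exponents. Resonances of order about $Q$ overlap when the corresponding harmonics of the generating function have amplitude $Q^{-4}$. One such harmonic changes the map by $Q^{s-3}$ in $C^s$. All $Q$ of them cost $Q^{s-2}$ with coherent phases, and $Q^{s-5/2}$ with random phases.

**Method.** We start from the key idea of [MR, §3]: over a finite time window, a well-ordered orbit is confined by orbits of a nearby rotation number, and ordering controls the resulting error.

For Theorem A we use this comparison at all scales. It gives square-root cancellation in Birkhoff sums, on average over the rotation number. The errors are summed as in Young integration [Y]. The result is fed into a Lagrangian KAM scheme (compare [LM]) with analytic smoothing [S].

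For Theorem B we follow the two-step plan of [Ma, MR]. Bumps along ordered periodic orbits force a gap in some orbit segment of any invariant circle, and finer bumps exploit that gap. Random signs, as in [SZ], let us do this for all rotation numbers at once. The final contradiction is the crossing criterion of converse KAM theory [MP].

Sections 2–3 and Sections 4–6 are independent, and their notation is separate. We write $\|a\|$ for the distance from $a\in\mathbb R$ to $\mathbb Z$.

## 2. A large sieve for ordered orbits

For $W\in L^2(\mathbb T)$ and $t>0$, define the seminorm
$$[W]_t^2=\sum_{q\in\mathbb Z}\min(1,|q|t)^2|\hat W(q)|^2 .$$
Splitting at frequency $1/t$ shows that $[W]_t$ is comparable to the infimum of $\|W_0\|_2+t\|W_1'\|_2$ over decompositions $W=W_0+W_1$. Hence $[W]_t\le Ct^\sigma$ if $W$ has $\sigma$-Hölder constant at most 1. Also, if $\phi_1,\phi_2$ lift circle diffeomorphisms, $\frac12\le\phi_i'\le2$ and $|\phi_1-\phi_2|=O(t)$, then
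$$[W\circ\phi_1]_t\le C[W]_t,\qquad \|W\circ\phi_1-W\circ\phi_2\|_2\le C[W]_t.\tag{1}$$

**Proposition 1.** *For $\frac12<\sigma<\frac34$ there are $K,B$ with the following property. Let $h_\omega$, $\omega\in\Omega\subset[0,1]$, be lifts of $C^1$ circle diffeomorphisms, and put $g_\omega(x)=h_\omega(h_\omega^{-1}(x)+\omega)$. Assume that for all $\omega,\omega'\in\Omega$,*
$$|h_\omega'-1|\le 1/K,\qquad |g_\omega-g_{\omega'}-(\omega-\omega')|\le|\omega-\omega'|/K.\tag{2}$$
*Let $F(x,X)=F(x+1,X+1)$ have $\sigma$-Hölder constant at most 1. Put*
$$G_\omega(\theta)=F(h_\omega(\theta),h_\omega(\theta+\omega)),\qquad S_n^\omega=\sum_{0\le i<n}G_\omega(\cdot+i\omega).$$
*Then for every power of two $n$, every $0<\rho\le1$ and every $\rho$-separated $E\subset\Omega$,*
$$\Big(\rho\sum_{\omega\in E}[S_n^\omega]_{n\rho}^2\Big)^{1/2}\le B(n^2\rho)^\sigma .$$

*Proof.* We induct on $n$, for all $\rho$ and $E$ together. The letters $m,k,R$ denote powers of two. Constants $C$ do not depend on $B$ or on the integer $K\ge10$. Write $\mathcal N(u)=(\rho\sum_Eu(\omega)^2)^{1/2}$. Since $\rho\,\#E\le2$, the case $n=1$ holds for large $B$.

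Let $n\ge2$. Partition $\mathbb R$ into half-open intervals $J$ of length $\Delta=K\rho$. In each $J$ meeting $E$, choose $\omega_J\in E\cap J$. For $\omega\in E\cap J$ put
$$\Lambda_m^\omega=\sum_{0\le i<m}G_{\omega_J}(\cdot+i\omega).$$

*Step 1: comparison with the nearby rotation number.* Let $\theta_i(\theta)=h_{\omega_J}^{-1}(h_\omega(\theta+i\omega))$. By (2), we have $\frac12\le\theta_i'\le2$ and
$$\theta_{i+1}-\theta_i=\omega+O(\rho),\qquad S_n^\omega=\sum_{i<n}G_{\omega_J}\circ\theta_i+O(n\Delta^\sigma).$$
Let $A_m=\sum_{i\in m\mathbb Z\cap[0,n)}\Lambda_m^\omega\circ\theta_i$. Then
$$A_m-A_{2m}=\sum_{i\in2m\mathbb Z\cap[0,n)}\big(\Lambda_m^\omega(\theta_{i+m})-\Lambda_m^\omega(\theta_i+m\omega)\big).$$
The two arguments in each term differ by $O(m\rho)$. Telescoping from $A_1$ to $A_n$ and using (1) gives
$$[S_n^\omega]_{n\rho}\le C\sum_{m\le n}\frac nm[\Lambda_m^\omega]_{m\rho}+Cn\Delta^\sigma.\tag{3}$$

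*Step 2: the linear sums.* We claim that for $m\le n$,
$$\mathcal N\big([\Lambda_m^\omega]_{m\rho}\big)\le C(BK^{1/2-\sigma}+K^\sigma)(m^2\rho)^\sigma.\tag{4}$$
We have $\hat\Lambda_m^\omega(q)=\hat G_{\omega_J}(q)D_m(q\omega)$, where $D_m(a)=\sum_{0\le l<m}e^{2\pi ila}$. Split the frequencies into blocks $R\le|q|<2R$. By the Hölder bound, the blocks with $R\Delta>1/16$ together contribute at most $Cm\Delta^\sigma\le CK^\sigma(m^2\rho)^\sigma$ to (4).

Fix a block with $R\Delta\le1/16$. Put $\lambda=Rm\rho$, and let $k_R$ be the largest power of two not exceeding $\min(m,n/2,1/(16R\Delta))$. Thus $k_R\asymp m/(1+K\lambda)$.

For $k\le k_R$, the points $\omega_J$ split into $O(1/(kR\Delta))$ sets that are $1/(kR)$-separated. The induction hypothesis therefore gives $\Delta\sum_J[S_k^{\omega_J}]_{1/R}^2\le CB^2(k/R)^{2\sigma}$. Since $|D_k(a)|\ge2k/\pi$ when $\|a\|\le1/(2k)$,
$$\Delta\sum_J\ \sum_{\substack{R\le|q|<2R\\ \|q\omega_J\|\le1/(2k)}}|\hat G_{\omega_J}(q)|^2\le CB^2k^{2\sigma-2}R^{-2\sigma}.\tag{5}$$

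Assign to $(J,q)$ the largest $k\le k_R$ with $\|q\omega_J\|\le1/(2k)$. If $k<k_R$, then $\|q\omega\|\ge1/(8k)$ on $J$. As $\#(E\cap J)\le K$, this gives
$$K^{-1}\sum_{\omega\in E\cap J}|D_m(q\omega)|^2\le16k^2.$$
If $k=k_R$, we use that the points $q\omega$ are $R\rho$-separated in an arc of length at most $1/8$. The same average is then at most
$$Cm^2\min\Big(1,\frac{1+1/\lambda}{K}\Big)\le Cm^2\frac{1+\lambda}{1+K\lambda}.$$
Combine these bounds with (5) and sum over $k$:
$$\rho\sum_{\omega\in E}\sum_{R\le|q|<2R}|\hat\Lambda_m^\omega(q)|^2\le CB^2(m/R)^{2\sigma}(1+\lambda)(1+K\lambda)^{1-2\sigma}.$$
The right side is at most $CB^2K^{1-2\sigma}(m^2\rho)^{2\sigma}(1+\lambda)\lambda^{1-4\sigma}$. The sum of $\min(1,\lambda)^2(1+\lambda)\lambda^{1-4\sigma}$ over $R$ is bounded because $\frac12<\sigma<\frac34$. This proves (4).

*Step 3.* Since $2\sigma>1$, (3) and (4) give
$$\mathcal N([S_n^\omega]_{n\rho})\le C(BK^{1/2-\sigma}+K^\sigma)(n^2\rho)^\sigma .$$
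Choose $K$ with $CK^{1/2-\sigma}\le\frac12$, and then $B\ge2CK^\sigma$. ∎

## 3. Proof of Theorem A

### 3.1 Set-up

We may assume $s<3$. Put
$$r=s+1,\quad\eta=\frac{r-7/2}{10},\quad\tau=1+\eta,\quad\nu=\tau+1,\quad\sigma=\tfrac12+\eta .$$
Choose $\gamma>0$ so that
$$\Omega_0=\{\omega\in[0,1]:\|q\omega\|\ge\gamma q^{-\tau}\text{ for all }q\ge1\}$$
has measure at least $1-\kappa/2$. Constants now depend on $r$ and $\gamma$ only. Set
$$w_j=(\eta/64)^j,\qquad\delta_j=\varepsilon^{1/3}w_j^\eta .$$

The map $f$ has a generating function $\mathcal L(x,X)=\frac12(X-x)^2+V(x,X)$, with $y=-\partial_1\mathcal L$ and $Y=\partial_2\mathcal L$. Exactness gives $V(x+1,X+1)=V(x,X)$. After subtracting a constant and cutting $V$ off outside $-1\le X-x\le2$, we have $\|V\|_{C^r}\le C\varepsilon$.

We use two standard facts.

*Analytic smoothing* [S]. Convolution gives real entire functions $V_j$ with the same periodicity such that $V_0=0$, $V_j\to V$ in $C^2$, and
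$$|V_{j+1}-V_j|\le C\varepsilon w_j^r\quad\text{for }|\operatorname{Im}x|,|\operatorname{Im}X|\le8w_j .$$
In particular $|D^2V_j|\le C\varepsilon$ on the strip of width $4w_j$. Let $\mathcal L_j=\frac12(X-x)^2+V_j$.

*Rüssmann's estimate* [R1]. Let $|\cdot|_w$ be the supremum over $|\operatorname{Im}\theta|<w$, and let $\nabla u=u(\cdot+\omega)-u$. For $\omega\in\Omega_0$ and periodic analytic $G$, the mean-zero solution $u=\nabla^{-1}G$ of $\nabla u=G-\int_0^1 G$ satisfies $|u|_{w'}\le C(w-w')^{-\tau}|G|_w$.

We construct decreasing sets $\Omega_j$ and, for $\omega\in\Omega_j$, real-analytic functions $h_j,U_j$ on the strip of width $2w_j$. The functions $h_j-\mathrm{id}$ and $U_j'$ are 1-periodic, and everything depends measurably on $\omega$. Put
$$\ell_j(\theta,I)=\mathcal L_j\big(h_j(\theta),h_j(\theta+\omega+I)\big)+U_j(\theta)-U_j(\theta+\omega+I).$$
Let $\mathcal D(w)=\{|\operatorname{Im}\theta|<w,\ |I|<w\}$. On $\mathcal D(w_j)$ we require:

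1. $\ell_j(\theta,0)$ is constant, and $|\partial_I\ell_j(\theta,0)|\le\delta_jw_j^\nu$.
2. $|\partial_I^2\ell_j-1|$ and $|h_j'-1|_{2w_j}$ are at most $C_0\sum_{i<j}\delta_i$.

For small $\varepsilon$ the bound in condition 2 is below $1/100$. The constants in §3.2 use only this, so they do not depend on $C_0$. We start with $h_0(\theta)=\theta$ and $U_0(\theta)=\omega\theta$.

### 3.2 The inductive step

Write $w,\delta,\ell$ for $w_j,\delta_j,\ell_j$.

*Newton correction.* Let $a=\partial_I^2\ell(\cdot,0)$ and $b=\partial_I\ell(\cdot,0)$. Choose the real constant $c$ so that $(c-b)/a$ has mean zero, and put $v=\nabla^{-1}((c-b)/a)$. Then
$$|c|+|\nabla v|_{w/2}\le C\delta w^\nu,\qquad|v|_{w/2}\le C\delta w .$$
Let $\phi=\mathrm{id}+v$, $h_{j+1}=h_j\circ\phi$ and $U^*=(U_j+c\,\mathrm{id})\circ\phi$. Cauchy's estimates give $|h_{j+1}'-h_j'|_{w/4}\le C\delta$. Replacing $(h_j,U_j)$ by $(h_{j+1},U^*)$ turns $\ell$ into
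$$\ell^*(\theta,I)=\ell(\phi(\theta),I^*)-c(\omega+I^*),\qquad I^*=I+v(\theta+\omega+I)-v(\theta).$$
With $\phi'$ and $v''$ evaluated at $\theta+\omega+I$,
$$\ell^*_I=(\ell_I-c)\phi',\qquad \ell^*_{II}=\ell_{II}\phi'^2+(\ell_I-c)v''.$$
At $I=0$ we have $I^*=\nabla v$ and $b+aI^*=c$. Taylor's formula and Cauchy's estimates give, on $\mathcal D(w/8)$,
$$\ell^*(\theta,0)=\text{const}+O(\delta^2w^{2\nu}),\qquad\ell_I^*(\theta,0)=O(\delta^2w^\nu).$$
Since $\ell_I-c=O(w)$ and $v''=O(\delta/w)$, the bound on $|\ell_{II}-1|$ increases by at most $C\delta$.

Put $g_j(x)=h_j(h_j^{-1}(x)+\omega)$. From $\phi(\theta+\omega)=\phi(\theta)+\omega+\nabla v(\theta)$ we get
$$|g_{j+1}-g_j|_{w/16}\le C\delta w^\nu.\tag{6}$$

*The next piece of the perturbation.* Let
$$P(\theta,I)=(V_{j+1}-V_j)\big(h_{j+1}(\theta),h_{j+1}(\theta+\omega+I)\big),\qquad G_\omega=P(\cdot,0).$$
Then $|P|\le C\varepsilon w^r$ on $\mathcal D(w/8)$. Define
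$$Y(\omega)=\sum_{q\ne0}\frac{|q|\,|\hat G_\omega(q)|}{\|q\omega\|},\qquad\Omega_{j+1}=\{\omega\in\Omega_j:Y(\omega)\le\varepsilon^{1/2}w^{\nu+2\eta}\}.$$
Let $Q_1=\nabla^{-1}\ell^*(\cdot,0)$ and $Q_2=\nabla^{-1}G_\omega$. Rüssmann's estimate gives
$$|Q_1'|_{w/16}\le C\delta^2w^\nu,\qquad|Q_2'|_{w/16}\le C\varepsilon w^{r-\nu}\le C\varepsilon^{1/2}w^{\nu+2\eta-1}.$$
For $\omega\in\Omega_{j+1}$ we also have $|Q_2'|\le2\varepsilon^{1/2}w^{\nu+2\eta}$ on $\mathbb R$. Since $4w_{j+1}=\eta w/16$, the three-lines theorem gives
$$|Q_2'|_{4w_{j+1}}\le C\varepsilon^{1/2}w^{\nu+\eta}.$$

Set $Q=Q_1+Q_2$ and $U_{j+1}=U^*+Q$. Then
$$\ell_{j+1}=\ell^*+P+Q(\theta)-Q(\theta+\omega+I).$$
This is constant at $I=0$, and for small $\varepsilon$,
$$|\partial_I\ell_{j+1}(\theta,0)|\le C\big(\delta^2w^\nu+\varepsilon w^{r-1}+\varepsilon^{1/2}w^{\nu+\eta}\big)\le\delta_{j+1}w_{j+1}^\nu .$$
The terms $P$ and $Q$ change $\ell^*_{II}$ by $O(\delta)$. So conditions 1 and 2 hold at step $j+1$.

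### 3.3 Dependence on the rotation number

We now verify (2). Let $\beta_j=\delta_j^{1/2}w_j^\nu$. Tildes mark objects belonging to $\tilde\omega$.

**Lemma 2.** *Let $\omega,\tilde\omega\in\Omega_j$ and $\beta=\tilde\omega-\omega$. If $|\beta|\ge\beta_j$, then $|\tilde g_{j+1}-g_{j+1}-\beta|\le C\delta_0^{1/2}|\beta|$ on $\mathbb R$.*

*Proof.* The number $C_1=3\beta_k/\beta_{k+1}$ does not depend on $k$. We first show, for $k\le j$, that
$$|\tilde g_k-g_k|_{w_k/2}\le C_1\beta_k\ \Longrightarrow\ |\tilde g_k-g_k-\beta|_{w_k/16}\le C\delta_0|\beta|+C\delta_kw_k^\nu.\tag{7}$$
Drop the index $k$ and put $u=U\circ h^{-1}$. By condition 1, $\mathcal L(x,gx)+u(x)-u(gx)$ is constant, and
$$\partial_2\mathcal L(x,gx)-u'(gx)=O(\delta w^\nu),\qquad\partial_1\mathcal L(x,gx)+u'(x)=O(\delta w^\nu).\tag{8}$$
The second relation follows from the first by differentiating the constant expression.

Let $z=\tilde u-u$. Since $\partial_{12}\mathcal L=-1+O(\varepsilon)$, (8) gives
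$$z'=(1+O(\varepsilon))(\tilde g-g)+O(\delta w^\nu).$$
Next, $\mathcal L(x,gx)+\tilde u(x)-\tilde u(gx)$ is a value of $\tilde\ell$ with $I=O(\beta_k)$. By conditions 1 and 2, it is constant up to $O(\delta w^{2\nu})$. Hence
$$\nabla(z\circ h)=\text{const}+O(\delta w^{2\nu})$$
on the strip of width $w/4$. The function $(z\circ h)'$ is periodic, so Rüssmann's estimate gives $(z\circ h)'=b_0+O(\delta w^\nu)$ on the strip of width $w/8$, for some constant $b_0$. Therefore
$$\tilde g-g=b_0(1+O(\delta_0))+O(\delta w^\nu)$$
on the strip of width $w/16$.

The circle map $h^{-1}\tilde gh$ has rotation number $\tilde\omega$, so it moves some real point by exactly $\tilde\omega$. At the image of that point under $h$, we have $\tilde g-g=\beta(1+O(\delta_0))$. Comparing the two expressions proves (7).

Let $i\le j$ be the least index with $\beta_i\le|\beta|$. Recall that $\tilde g_0-g_0=\beta$. If $i=0$, summing (6) proves the lemma.

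Otherwise the hypothesis of (7) holds for $k=0$. If it holds for some $k<i$, then (6), (7) and $|\beta|<\beta_k$ give
$$|\tilde g_{k+1}-g_{k+1}|_{w_{k+1}/2}\le3\beta_k=C_1\beta_{k+1}.$$
So we may apply (7) with $k=i-1$ and add the later increments (6). The total error is at most $C\delta_0|\beta|+C\delta_{i-1}w_{i-1}^\nu\le C\delta_0^{1/2}|\beta|$. ∎

### 3.4 The measure estimate and convergence

Fix $j$, and put $w=w_j$ and $R=w^{-1-\eta}$. By analyticity of $G_\omega$, the frequencies $|q|>R$ contribute $O(\varepsilon w^{10})$ to $Y$.

Group the other frequencies by the condition $1/(4n)<\|q\omega\|\le1/(2n)$, with $n$ a power of two. By the Diophantine condition, only $n\le CR^\tau$ occur, and each group has at most $CR^\tau/n$ members. Let $S_n^\omega$ be the Birkhoff sums of $G_\omega$. Within a group,
$$|\hat G_\omega(q)|/\|q\omega\|\le C|\hat S_n^\omega(q)|,\qquad|q|\le R\min(1,|q|w).$$
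The Cauchy–Schwarz inequality gives
$$Y(\omega)\le C\sum_{n\le CR^\tau}R\,(R^\tau/n)^{1/2}[S_n^\omega]_w+C\varepsilon w^{10}.$$

For each such $n$ take $\rho=\max(w/n,\beta_j)$, so that $w\le n\rho\le Cw^{1-2\eta}$. By Lemma 2, the maps $h_{j+1}$ satisfy (2) on every set $\Omega_j\cap(t+\rho\mathbb Z)$. The function $V_{j+1}-V_j$ has $\sigma$-Hölder constant at most $C\varepsilon w^{r-\sigma}$. Apply Proposition 1 to these sets and average over $t\in[0,\rho)$:
$$\big\|[S_n^\omega]_w\big\|_{L^2(\Omega_j)}\le C\varepsilon w^{r-\sigma}(nw^{1-2\eta})^\sigma\le C\varepsilon w^{r-2\eta}n^\sigma .$$
Since $(1+\eta)(1+\tau\sigma)\le\frac32+4\eta$, it follows that
$$\|Y\|_{L^2(\Omega_j)}\le C\varepsilon w^{r-2\eta}R^{1+\tau\sigma}\le C\varepsilon w^{r-3/2-6\eta}=C\varepsilon w^{\nu+3\eta}.$$
By Chebyshev's inequality, $\Omega_j\setminus\Omega_{j+1}$ has measure at most $C\varepsilon w_j^{2\eta}$. So $\Omega=\bigcap_j\Omega_j$ has measure at least $1-\kappa$ for small $\varepsilon$.

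For $\omega\in\Omega$, the $h_j$ converge in $C^1(\mathbb R)$ to the lift $h$ of a circle diffeomorphism. Passing to the limit in (8) gives
$$\partial_2\mathcal L(h(\theta-\omega),h(\theta))+\partial_1\mathcal L(h(\theta),h(\theta+\omega))=0 .$$
Since $0\le h(\theta+\omega)-h(\theta)\le1$, the cutoff plays no role. Thus
$$\theta\mapsto\big(h(\theta),-\partial_1\mathcal L(h(\theta),h(\theta+\omega))\big)$$
parametrizes an invariant $C^1$ graph and conjugates the rotation by $\omega$ to $f$ on it. This proves Theorem A. ∎

## 4. Tools for Theorem B

Fix $r$ with $\max(3,s+1)<r<7/2$, and an integer $M>70/(7/2-r)$. Let $K$ be a large integer and $T=K^M$. Constants do not depend on $K$, and $o(\cdot)$ refers to $K\to\infty$.

We use Hamiltonians $H=\frac12y^2+V(x,y,t)$. Here $V$ is smooth and invariant under the group $\mathcal G$ generated by
$$(x,y,t)\mapsto(x+1,y,t),\quad(x,y,t+1),\quad(x+t,y+1,t).$$
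This group maps orbits to orbits, and the images of $[0,1]^3$ cover $\mathbb R^3$. The time-one map is exact area-preserving, and it also descends to $\mathbb T^2$. It tends to $f_0$ in $C^s$ when $\sup_t\|V(\cdot,t)\|_{C^r}\to0$.

### 4.1 Comparison of orbits

A *path* is a $C^1$ curve $z=(x,y)$ in $\mathbb R^2$, defined on an interval $I$ of length at most $T$. Put
$$|z|_I=\sup_I\big(|x|/T+|y|+|\dot x|\big).$$
A path is *$\varrho$-close to $H$* if $|z-z^0|_I\le\varrho$ for some $H$-orbit $z^0$. We call $H$ *$(\theta,\varrho)$-tame* if $|D^2_{x,y}V|\le\theta/T$ everywhere and
$$\Big|\int_IV_{xx}(z(t),t)\,dt\Big|\le\theta/T$$
for every path that is $\varrho$-close to $H$. Throughout this section, $H^0$ is $(\theta,\varrho)$-tame with $\theta=o(1)$.

**Lemma 3.** *(a) Let $(\xi,v)$ be the difference of two $H^0$-orbits, with value $(\xi_0,v_0)$ at $t_0$. For $|t-t_0|\le T$,*
$$|v-v_0|+|\dot\xi-v_0|\le\frac{C\theta}T\big(|\xi_0|+(1+|t-t_0|)|v_0|\big).$$

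*(b) Let $z$ and $z^0$ be orbits of $H^0+W$ and $H^0$ that agree at $t_0\in I$, where $|I|\le T$. Suppose that $10E\le\varrho$ and $|W_y|\le E$. Suppose also that $|\int_{I'}W_x(z(t),t)\,dt|\le E$ for each interval $I'\subset I$ on which $z$ is $10E$-close to $H^0$. Then $|z-z^0|_I\le6E$, and on $I$,*
$$\dot x-\dot x^0=W_y-\int_{t_0}^tW_x+O(\theta E),$$
*where the derivatives of $W$ are evaluated along $z$.*

*Proof.* Consider the system
$$\dot\xi=v+b\xi+cv+e_1,\qquad\dot v=-a\xi-bv+e_2,$$
where $|b|,|c|\le\theta/T$ and $|\int a|\le\theta/T$ over all subintervals. Let $\mathcal M$ be the supremum of $|v-v_0|+|\dot\xi-v_0|$ between $t_0$ and $t$. Integrating $a\xi$ by parts gives
$$\Big|v-v_0-\int_{t_0}^te_2\Big|+\Big|\dot\xi-v_0-e_1-\int_{t_0}^te_2\Big|\le\frac{C\theta}T\big(|\xi_0|+(1+|t-t_0|)(|v_0|+\mathcal M)\big).$$
The term containing $\mathcal M$ can be absorbed because $\theta=o(1)$.

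For (a), apply this to the variational equation and integrate along the segment joining the initial values.

For (b), the difference $z-z^0$ solves such a system with $e_1=W_y$ and $e_2=-W_x$. Its coefficients are second derivatives of the potential, averaged over the segment from $z^0(t)$ to $z(t)$. Tameness bounds them as long as $z-z^0$ has norm at most $10E$. The estimate then improves $10E$ to $6E$, so by continuity it holds on all of $I$. ∎

### 4.2 Tubes

Fix $\chi,\phi\in C_c^\infty(-1,1)$. Require $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$, and
$$\varsigma\phi'(u)=u-\varsigma/2\quad\text{for }\varsigma=\pm1,\ |u-\varsigma/2|\le\tfrac14.\tag{9}$$
Require also $\int u^i\phi(u)\,du=0$ for $0\le i\le10$. This can be arranged by modifying $\phi$ on $(\frac34,1)$.

A *tube* $\alpha$ of width $w$ and duration $L$ has a central time $t_\alpha$ and an axis $z_\alpha=(x_\alpha,y_\alpha)$, which is an $H^0$-orbit. It is the set
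$$|t-t_\alpha|\le L,\qquad|x-x_\alpha(t)|\le w,\qquad|y-y_\alpha(t)|\le w,$$
and it carries the bump
$$\Phi_\alpha=\chi\Big(\frac{t-t_\alpha}L\Big)\,\phi\Big(\frac{x-x_\alpha(t)}w\Big)\,\chi\Big(\frac{y-y_\alpha(t)}w\Big).$$
We allow $L=\infty$, in which case the first factor is 1.

Let $1\le m\le T$. A locally finite family of tubes with common $w$ and $L$ is *$m$-separated* if, for $\alpha\ne\alpha'$ and $|t-t_\alpha|,|t-t_{\alpha'}|\le2L$,
$$|x_\alpha(t)-x_{\alpha'}(t)|\le2w\ \Longrightarrow\ |y_\alpha(t)-y_{\alpha'}(t)|\ge w/m .$$
Each point then lies in at most $3m$ tubes. A tube met by a path is *slow* for that path if $|y-y_\alpha|<w/(4m)$ at some meeting time. Otherwise it is *fast*.

**Lemma 4.** *Let the family be $m$-separated, with $m/L=o(1)$. Let $z$ be $\lambda w$-close to $H^0$ on $I$, where $\lambda\ge1/T$ and $\lambda m=o(1)$. Then at each time $z$ lies in at most one slow tube, and for $k=1,2$,*
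$$\sum_{\alpha\text{ fast}}\Big|\int_Iw^k\partial_x^k\Phi_\alpha(z(t),t)\,dt\Big|\le Cm(1+\lambda|I|)\log T+C|I|(m/L)^{11}.$$

*Proof.* Suppose $z$ meets $\alpha$ at time $t_0$. Put $(\xi,v)=z-z_\alpha$ and $v_0=v(t_0)$. Lemma 3(a) gives, on $I$,
$$|v-v_0|+|\dot\xi-v_0|\le C\lambda w+C\theta(1+|t-t_0|)|v_0|/T.\tag{10}$$
For a slow tube it follows that $|v|<w/(2m)$ throughout $I$. Separation then gives the first assertion.

For a fast tube put $m_\alpha=w/|v_0|\in[1,4m]$. By (10), both $v$ and $\dot\xi$ equal $(1+o(1))v_0$ on $I$. Hence $I_\alpha=\{t\in I:|\xi|\le w\}$ is an interval of length at most $3m_\alpha$. If it contains an endpoint of $I$, bound the integral by $Cm_\alpha$.

Otherwise $|I_\alpha|\ge m_\alpha$. On $I_\alpha$ the right side of (10) is $O(\lambda w)$. Replace $\xi$ by $\xi(t_0)+v_0(t-t_0)$ and $v$ by $v_0$, and extend the integral to $\mathbb R$. The error is $O(\lambda m_\alpha^2)$. The new integral is $O(m_\alpha(m_\alpha/L)^{11})$, by Taylor expansion of the time cutoff and the vanishing moments. So the original integral is at most
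$$C|I_\alpha|\big(\lambda m_\alpha+(m_\alpha/L)^{11}\big).$$

Now fix $t$ and consider the fast tubes with $t\in I_\alpha$. Their values $v(t)$ are $w/m$-separated and satisfy $w/(5m)\le|v(t)|\le2w$. Over these tubes, therefore, $\sum m_\alpha\le Cm\log T$ and $\sum m_\alpha^{11}\le Cm^{11}$. Integrate over $t\in I$ and add the contributions of the two endpoints. ∎

**Lemma 5.** *Let the family be $m$-separated and $\mathcal G$-invariant, with $T^{-2}\le w\le1$. Suppose distinct tubes in the same $\mathcal G$-class are disjoint. Then there are signs $\varsigma_\alpha$, constant on classes, such that*
$$\sup_t\Big\|\sum_\alpha\varsigma_\alpha\Phi_\alpha(\cdot,t)\Big\|_{C^r}\le Cw^{-r}\sqrt{m\log T}.$$

*Proof.* Give the classes independent random signs, and call the sum $\Psi$. Let $\partial^k$ be a derivative in $(x,y)$ of order $|k|\le4$. At each point, $w^{|k|}\partial^k\Psi$ is a sum of at most $3m$ independent, bounded, centred variables.

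By Hoeffding's inequality, with positive probability all these sums are at most $C\sqrt{m\log T}$ on a grid of mesh $T^{-3}$ in $[0,1]^3$. Their Lipschitz constants on that cube are $O(m/w)=O(T^3)$. So the bound holds on the cube, and by invariance everywhere. Interpolation gives the $C^r$ bound. ∎

## 5. The construction

### 5.1 Opening the resonances

Let $J=M-1$. For $0\le j\le J$ put
$$w_j=K^{-j-1},\qquad\mu_j=(\log K)^{j-M},\qquad E_j=\mu_jw_j/T.$$
Starting from $H_0=\frac12y^2$, we construct $H_j=H_{j-1}+W_j$ so that $H_j$ is $(C\mu_j,w_j/(2T))$-tame and $|D_{x,y}W_j|\le T^{-2}$.

By Lemma 3(a), the time-one map of $H_{j-1}$ has uniform twist. Aubry–Mather theory [MF] therefore gives, for each reduced fraction $p/q$, an orbit with $x(t+q)=x(t)+p$ whose translates $x(\cdot+k)+l$, $k,l\in\mathbb Z$, are totally ordered at integer times.

Choose one such orbit for each $p/q\in[0,1)$ with $K^{j-1}<q\le K^j$, including $q=1$ when $j=1$. Take their $\mathcal G$-images as axes of tubes of width $w_j$ and infinite duration.

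We first bound the gaps in these orbits. Suppose the difference of two orbits of a tame Hamiltonian satisfies $\xi(n)\ge0$ for all $n\in\mathbb Z$. Lemma 3(a) and $\xi(\pm T)\ge0$ give
$$T|v(0)|\le2\xi(0),\qquad\xi(n)\le4\xi(0)\quad(|n|\le T).\tag{11}$$
For distinct ordered translates of a periodic orbit, $\sum_{0\le n<q}\xi(n)$ is a positive integer of the form $kp+lq$. This is the $\ell^1$ identity of [MR, §3.1]. By (11), *distinct translates are at least $1/(4q)$ apart at every integer time*.

The family is $K^j$-separated. Indeed, suppose that axes $x,x'$, with rotation numbers $p/q,p'/q'$, have $|\xi|\le2w_j$ and $|v|<w_j/K^j$ at time $t$. Then $|\xi|\le Cw_j=o(K^{-j})$ on $[t-1,t+K^j]$. With $n=\lfloor t\rfloor$, we get
$$|x'(n+q)-p-x'(n)|<1/(4q').$$
Thus $x'(\cdot+q)-p=x'$, so $p'/q'=p/q$. The axes are then translates of each other, and the gap bound shows that they coincide.

Distinct tubes of one class are disjoint. Along an axis, $y$ differs from the rotation number by $o(1)$, because the potential has gradient $O(T^{-2})$ and $q\le T$. Rotation numbers within a class differ by integers, so intersecting tubes of one class have the same rotation number. Their axes are $O(w_j)$ apart at a neighbouring integer time, so they coincide.

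With the signs of Lemma 5, set
$$W_j=\frac{\mu_jw_j^2}{T^2}\sum_\alpha\varsigma_\alpha\Phi_\alpha .$$
At most $3K^j\le3T/K$ tubes overlap. Hence $|D_{x,y}W_j|\le T^{-2}$, $|\partial_yW_j|=o(E_j)$ and $|D^2_{x,y}W_j|\le\mu_j/T$.

Apply Lemma 4 with $\lambda=1/T$ to a path that is $w_j/T$-close to $H_{j-1}$. Fast tubes contribute $O(K^j\log T)=o(T)$, and slow tubes contribute $O(T)$. Along such a path, therefore,
$$\Big|\int_I\partial_xW_j\Big|\le CE_j,\qquad\Big|\int_I\partial_x^2W_j\Big|\le C\mu_j/T .$$
By Lemma 3(b), orbits of $H_j$ and $H_{j-1}$ that agree at a time in $I$ satisfy
$$|z-z^0|_I\le CE_j=o(w_j/T)\qquad(|I|\le T).\tag{12}$$
So a path that is $w_j/(2T)$-close to $H_j$ is $w_j/T$-close to $H_{j-1}$. Tameness of $H_j$ now follows from that of $H_{j-1}$ and the bounds above. This completes the induction.

### 5.2 Placing the lenses

The last perturbation consists of short tubes, which we call *lenses*. Put
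$$N=\frac T{K^2},\quad F=\frac T{K^9},\quad L=\frac T{K^{19}},\quad m=\frac LK,\quad D=\frac1{K^7T},\quad w=\frac1{K^{23}T}.$$
These choices give
$$E_*:=\frac{Tw}{F^2}=\frac DN=\frac w{KL}=\frac1{K^5T^2},\qquad TE_*=\frac{Nw}m=K^2D .$$
Let $f_J$ be the time-one map of $H_J$. Let $d$ be the distance on $\mathbb R^2$ or $\mathbb T^2$ induced by the norm $|x|+N|y|$. By Lemma 3(a), the flow of $H_J$ is $C$-bi-Lipschitz for $d$ over times up to $10N$.

Call $z\in\mathbb T^2$ *free* if the $x$-coordinates of the points $f_J^nz$, $|n|\le10N$, are pairwise at least $K^3D$ apart in $\mathbb T$.

**Lemma 6.** *There are a constant $c>0$ and a finite set $Z\subset\mathbb T^2$ such that:*

1. *Each point of $Z$ has the form $f_J^nz$, with $z$ free and $0\le n\le N$.*
2. *For $\zeta,\zeta'\in Z$ and $|k|\le4F$, we have $d(f_J^k\zeta',\zeta)\ge cK^3D$ unless $\zeta=\zeta'$ and $k=0$.*
3. *Every free $z$ satisfies $d(f_J^nz,Z)\le D$ for some $|n|\le2N$.*

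*Proof.* We add points satisfying property 1 one at a time. Whenever $\zeta'$ is added after $\zeta$, we require
$$d(f_J^k\zeta',\zeta)>D\ \ (|k|\le N),\qquad d(f_J^k\zeta',\zeta)>K^3D\ \ (|k|\le4F).\tag{13}$$
Together with freeness and the bi-Lipschitz bound, this gives property 2. It also shows that the points $f_J^{-k}\zeta$ are $cD$-separated when $\zeta$ ranges over $Z$ and $k$ over a subinterval of $[-2N,2N]$ of length $N$.

Suppose a free point $z$ violates property 3. Consider the pairs $(k,\zeta)$ with $|k|\le2N$ and $d(f_J^kz,\zeta)\le K^3D$. For each of them, $f_J^{-k}\zeta$ lies within $CK^3D$ of $z$. Comparing areas shows that there are at most $CK^6$ such pairs.

Since $K^6F=N/K$, some integer $n\in[0,N]$ is farther than $4F$ from all these $k$. The point $\zeta'=f_J^nz$ then satisfies (13), and we add it to $Z$. The process stops because $Z$ is $D$-separated. ∎

For each $\zeta\in\mathbb R^2$ projecting to $Z$ and each $n\in\mathbb Z$, take a lens of width $w$ and duration $L$. Its central time is $n$, and its axis is the $H_J$-orbit through $\zeta$ at time $n$. This family is $\mathcal G$-invariant.

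By property 2, distinct lenses with $|t_\alpha-t_{\alpha'}|\le4F$ satisfy
$$d(z_\alpha(t),z_{\alpha'}(t))\ge c'K^3D\qquad(|t-t_\alpha|\le N).\tag{14}$$
Since $Nw/m=K^2D$, the family is $m$-separated. If two lenses of one class intersect, their axes are $O(w)$ apart in both coordinates at a neighbouring integer time. Property 1 forces their central times to agree, and then the lenses coincide.

With the signs of Lemma 5, set
$$W_*=\frac{10w^2}{LF}\sum_\alpha\varsigma_\alpha\Phi_\alpha,\qquad H=H_J+W_* .$$
Let $f$ be the time-one map of $H$. Since $w_j\ge1/T$, Lemma 5 gives, uniformly in $t$,
$$\|W_j\|_{C^r}\le CT^{r-7/2},\qquad\|W_*\|_{C^r}\le CK^{28}T^{-2}(K^{23}T)^{r-2}T^{1/2}\le CK^{63}T^{r-7/2}.$$
By the choice of $M$, **$f\to f_0$ in $C^s$**. In particular, $f$ is a twist map for large $K$.

### 5.3 The effect of the lenses

Let $z$ be an $H$-orbit, and put $E=(20\|\phi'\|_\infty+1)w/F$. Suppose that $z$ is within $10E$ of an $H_J$-orbit $z^0$ on an interval of length at most $2F$.

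Any slow lens satisfies $d(z^0,z_\alpha)\le CK^2D$ on that interval. By (14), there is at most one slow lens. In Lemma 4, with $\lambda=10E/w$, the fast lenses contribute
$$O(m\log T+FK^{-11})=o(L).$$
Hence $|\int\partial_xW_*|\le E$ along $z$ on that interval. Moreover, $|\partial_yW_*|\le Cwm/(LF)=o(w/F)$.

Lemma 3(b) therefore applies on every interval $I$ of length at most $2F$. If $z^0$ is the $H_J$-orbit agreeing with $z$ at $t_0\in I$, then $|z-z^0|_I\le6E$ and
$$\dot x-\dot x^0=-\frac{10w^2}{LF}\,\varsigma_\alpha\int_{t_0}^t\partial_x\Phi_\alpha(z(t'),t')\,dt'+o(w/F).\tag{15}$$
Here $\alpha$ is the slow lens, and the first term is absent if there is none.

Summing over intervals of length $F$ gives $|\int_I\partial_xW_*|\le CE_*$ along any $H$-orbit whenever $|I|\le T$. A second application of Lemma 3(b) yields
$$|z-z^0|_I\le CE_*\qquad(|I|\le T).\tag{16}$$

## 6. Proof of Theorem B

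Suppose that $f$ has an invariant circle $\Gamma$. By Birkhoff's theorem [H1, Ch. I], $\Gamma$ is a Lipschitz graph. Let $g$ be the induced increasing homeomorphism of $\mathbb R$, and let $\omega$ be its rotation number.

Orbits on $\Gamma$ keep their order at integer times. Combine (16) with the proof of (11). For the difference of two such orbits with $\xi(0)\ge0$, we get
$$|v(0)|\le2\xi(0)/T+CE_*,\qquad0\le\xi(n)\le4\xi(0)+CK^2D\quad(|n|\le T).\tag{17}$$

Let $q$ be the least minimizer of $\|q\omega\|$ over $1\le q\le T/K$, and let $p$ be a nearest integer to $q\omega$. Then $p$ and $q$ are coprime. Put $G=g^q-p$. We use the notation
$$\Delta_S\xi=\xi(S)+\xi(-S)-2\xi(0)=\int_0^S\big(\dot\xi(t)-\dot\xi(-t)\big)\,dt .$$

**Step 1: some $x$ satisfies $|G(x)-x|\ge K^4D$.**

Suppose not. Let $j$ be the stage of §5.1 that treats the denominator $q$, and let $\alpha$ be one of its tubes with rotation number $p/q$. Let $S$ be the largest multiple of $q$ not exceeding $T/2$, so that $S\ge T/3$. Put $I=[-S,S]$.

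Take the $H$-orbits $z_\pm$ on $\Gamma$ with
$$x_\pm(0)=x_\alpha(0)+w_j(\varsigma_\alpha/2\pm1/8).$$
By assumption, between time $0$ and each of the times $S$ and $-S$, the function $x_\pm-x_\alpha$ changes by at most $(T/q)K^4D\le w_j/K$. So $\xi=x_+-x_-$ satisfies
$$|\Delta_S\xi|\le4w_j/K.\tag{18}$$

Let $\bar z_\pm$ and $z_\pm^0$ be the orbits of $H_j$ and $H_{j-1}$ with the same initial values as $z_\pm$. By (12) and (16),
$$|z_\pm-\bar z_\pm|_I=o(E_j),\qquad|\bar z_\pm-z_\pm^0|_I=o(w_j/T).$$
Thus $x_\pm^0-x_\alpha$ changes by $o(w_j)$ between times $0$ and $S$. Lemma 3(a) forces $y_\pm^0(0)-y_\alpha(0)=o(w_j/T)$. Consequently, throughout $I$,
$$\bar x_\pm-x_\alpha=w_j\big(\varsigma_\alpha/2\pm1/8+o(1)\big),\qquad\bar y_\pm-y_\alpha=o(w_j/T).$$

So $\bar z_\pm$ stays in the tube $\alpha$, which by Lemma 4 is its only slow tube. Lemmas 3(b) and 4, together with (9), give
$$\dot{\bar x}_\pm-\dot x_\pm^0=\mp\frac{E_jt}{8T}+o(E_j).$$
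By Lemma 3(a), $\Delta_S(x_+^0-x_-^0)=O(\mu_{j-1}w_j)=o(\mu_jw_j)$. Therefore
$$\Delta_S\xi=-\mu_jw_j\Big(\frac{S^2}{4T^2}+o(1)\Big).$$
This contradicts (18), because $K\mu_j\to\infty$.

**Step 2: $\Gamma$ contains a free point.**

Take $x$ from Step 1 and put $x_n=g^n(x)$. Apply (17), starting at time $n$, to the orbits through $x$ and $G(x)$. It gives $|G(x_n)-x_n|\ge K^4D/5$ for $|n|\le T$. Since $G^{-1}(x_n)=x_{n-q}+p$, also
$$|G^{\pm1}(x_n)-x_n|\ge K^4D/5\qquad(|n|\le10N).$$

Let $1\le k\le20N$ and $l\in\mathbb Z$. We claim that for every $x'$,
$$|g^k(x')-l-x'|\ge\min_\pm|G^{\pm1}(x')-x'|.\tag{19}$$
If $k\omega-l>|q\omega-p|$, then $g^k-l>G^{\pm1}$ everywhere, because a lift with positive rotation number moves every point to the right. One of the two points $G^{\pm1}(x')$ is at least $x'$, so (19) follows. The case $k\omega-l<-|q\omega-p|$ is symmetric.

By the choice of $q$, the only remaining case is $k\omega-l=\pm(q\omega-p)$, and then $q\le k$. If $q\omega=p$, then $g^k-l$ is a positive power of $G$, and (19) follows by monotonicity. If $q\omega\ne p$, note that $(k\mp q)\omega$ is an integer and $0\le k\mp q\le40N\le T/K$. Minimality forces $(k,l)=(q,p)$, and (19) holds again.

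Thus the points $x_n$, $|n|\le10N$, are $K^4D/5$-separated in $\mathbb T$. By (16), the $H_J$-orbit with the same initial value differs from them in $x$ by $O(K^2D)$. So the point of $\Gamma$ above $x$ is free.

**Step 3: two orbits on $\Gamma$ cross.**

By Step 2, Lemma 6(3) and (16), some point of $\Gamma$ differs from a lift $\zeta$ of a point of $Z$ by $O(K^2D)$ in $x$ and by $O(E_*)$ in $y$. Let $\alpha$ be the lens centred at $\zeta$ at time 0. By (17), every point of $\Gamma$ with $|x-x_\alpha(0)|\le w$ has $|y-y_\alpha(0)|\le CE_*$.

Take the $H$-orbits $z_\pm$ on $\Gamma$ with
$$x_\pm(0)=x_\alpha(0)+w(\varsigma_\alpha/2\pm1/8).$$
Recall that $LE_*=w/K$. By Lemma 3(a) and (16), for $|t|\le L$,
$$x_\pm-x_\alpha=w\big(\varsigma_\alpha/2\pm1/8+o(1)\big),\qquad y_\pm-y_\alpha=O(E_*).$$
So $\alpha$ is the slow lens for both orbits on $[-F,F]$.

Let $\xi=x_+-x_-$, and let $\xi^0$ be the corresponding difference for the $H_J$-orbits with the same initial values. By (9) and (15),
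$$\dot\xi-\dot\xi^0=-\frac{5w}{2LF}\int_0^t\chi(t'/L)\,dt'+o(w/F)\qquad(|t|\le F).$$
For $t\ge L$ we have $\int_{-t}^t\chi(t'/L)\,dt'\ge L$. Also, by Lemma 3(a),
$$|\Delta_F\xi^0|\le C\mu_J\frac FT(w+FE_*)=o(w).$$
Hence $\Delta_F\xi\le-\frac52w+o(w)$. Since $\xi(0)=w/4$, we obtain
$$\xi(F)+\xi(-F)\le-2w+o(w)<0 .$$
But $F$ is an integer, and orbits on $\Gamma$ keep their order at integer times. This contradiction shows that $f$ has no invariant circle for large $K$, and proves Theorem B. ∎
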